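\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{theoremA}{Theorem~A}
\newtheorem*{theoremB}{Theorem~B}

\newcommand{\Irr}{{\mathrm{Irr}}}
\newcommand{\cd}{{\mathrm{cd}}}
\newcommand{\dl}{{\mathrm{dl}}}
\newcommand{\Sp}{{\mathrm{Sp}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\GU}{{\mathrm{GU}}}
\newcommand{\Cent}{{\mathrm{C}}}
\newcommand{\Zen}{{\mathrm{Z}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Derived lengths of normal subgroups]{Character degrees and solvable normal subgroups of arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20C15; Secondary 20D10}
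\keywords{character degree; derived length; normal subgroup; Taketa inequality; Weil representation}

\begin{abstract}
Let $N$ be a solvable normal subgroup of a finite group $G$, and let $\cd(G|N)$ be the set of degrees of those irreducible characters of $G$ whose kernels do not contain $N$. We prove that the derived length of $N$ is at most $|\cd(G|N)|$. No hypothesis is placed on $G/N$; in this generality, Isaacs and Knutson had obtained a quadratic bound. We also show that if $\chi$ is a faithful irreducible character of $G$, then the required number of degrees is already reached by $\chi(1)^2$, and that the exponent $2$ is best possible.
\end{abstract}

\maketitle

\section{Introduction}

For a finite group $G$, write $\Irr(G)$ for its set of irreducible complex characters and $\cd(G)$ for the set of their degrees. Much of what is known about $\cd(G)$ concerns one of two invariants. The first is the prime graph $\Delta(G)$, which records the pairs of primes that divide a common degree; see the survey \cite{Lewis08}. The second is the number $|\cd(G)|$. For the prime graph, several theorems on solvable groups have been carried over to all finite groups. P\'alfy's condition \cite{Palfy} has a counterpart due to Moret\'o and Tiep \cite{MT}, and Tong-Viet \cite{TV} determined the cubic prime graphs of solvable and nonsolvable groups alike. The prime graph cannot bound the derived length, since it is a single vertex for every nonabelian $p$-group. For that purpose one has to count degrees.

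The question studied here is the following: how far does the number of character degrees of an arbitrary finite group restrict its solvable normal subgroups? The model is Taketa's argument \cite{Taketa}, which shows that the derived length of a monomial group satisfies $\dl(G)\leq|\cd(G)|$. The Isaacs--Seitz conjecture asserts this inequality for all solvable groups. Isaacs \cite{Isaacs75} gave the first linear bound, and Berger \cite{Berger} proved the conjecture for groups of odd order. Gluck \cite{Gluck} showed that $\dl(G)\leq 2|\cd(G)|$, which was refined in \cite{Kildetoft}. Keller \cite{Keller} bounded the derived length modulo the Fitting subgroup logarithmically in $|\cd(G)|$. A proof of the conjecture was announced in \cite{Pre17}, but the later accounts \cite{Moreto,Pre26} treat it as open, and we make no use of that preprint.

Isaacs and Knutson \cite{IK} gave the problem a form that makes sense in every finite group. For $N\unlhd G$, put
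\[\cd(G|N)=\{\chi(1)\mid \chi\in\Irr(G),\ N\not\leq\ker\chi\}.\]
For solvable $N$, they bounded $\dl(N)$ by a quadratic function of $|\cd(G|N)|$, and by a linear function when $G$ is solvable as well. They obtained the inequality $\dl(N)\leq|\cd(G|N)|$ when $N$ is nilpotent and when $|\cd(G|N)|\leq 2$. For three degrees they had to assume that $G$ is $p$-solvable for every prime $p$ dividing $|N|$. Variants for $\pi$-separable groups are considered in \cite{Pre26}, but we know of no linear bound for arbitrary $G$. Our main result is that the exact inequality always holds.

\begin{theoremA}
Let $G$ be a finite group and let $N$ be a solvable normal subgroup of $G$. Then $\dl(N)\leq|\cd(G|N)|$.
\end{theoremA}

In particular, the solvable radical of any finite group $G$ has derived length at most $|\cd(G)|$. The Isaacs--Seitz inequality is the special case $N=G$. The proof also shows where the degrees lie.

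\begin{theoremB}
Let $G$ be a finite group, let $N$ be a solvable normal subgroup of $G$ and let $\chi\in\Irr(G)$. Then the derived length of $N/(N\cap\ker\chi)$ is at most the number of members of $\cd(G|N)$ not exceeding $\chi(1)^2$.
\end{theoremB}

Equality occurs in Theorem~A for derived lengths up to five, and the exponent $2$ in Theorem~B cannot be lowered. Neither proof uses the classification of finite simple groups.

We take three ideas from earlier work. These are Taketa's use of a permutation character, the passage to a symplectic chief factor as in \cite{Isaacs75,Berger,Gluck}, and the comparison of $p$-parts of degrees, which comes from the nilpotent case in \cite{IK}. The difficulty in combining them is that a degree found at one step of the derived series may coincide with a degree found at another. We deal with this by attaching a \emph{weight} to certain induced characters. Least weights, unlike least degrees, increase strictly along the derived series. When $G/N$ is nonsolvable, the characters induced from linear characters can be too large for our purpose, and we use Weil representations instead.

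In Section~\ref{sec2}, we define character pairs and their weights, and reduce a pair to a symplectic chief factor. In Section~\ref{sec3}, we show that an irreducible symplectic group has a pair of small weight, apart from exceptions in five small spaces (Proposition~\ref{symplectic}). Theorems~A and~B are proved in Section~\ref{sec4}. The last section contains examples and a conjecture.

Groups are finite throughout, and the notation for characters is that of \cite{Isaacs}. If $L\unlhd G$ and $\theta\in\Irr(L)$, then $I_G(\theta)$ is the inertia group of $\theta$, and $\Irr(G|\theta)$ is the set of irreducible characters lying over $\theta$. For a prime $r$, we write $n_r$ for the $r$-part of an integer $n$. We often use the fact that every character $\Theta$ has an irreducible constituent $\chi$ with $\chi(1)_r\leq\Theta(1)_r$.

\section{Character pairs of groups}\label{sec2}

In this section, $L\leq M$ are normal subgroups of $G$ such that $L$ is solvable, $L\neq1$ and $M'\leq L$.

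Suppose that $L\leq S\leq M$ and that $\alpha$ is an $S$-invariant linear character of $L$. Then
\[\langle x,y\rangle=\alpha([x,y])\]
is an alternating bimultiplicative form on $S$. Its radical $R$ equals $\Zen(\theta)$ for every $\theta\in\Irr(S|\alpha)$. By \cite[Theorem~2.31]{Isaacs}, all these characters have the same degree
\[\eps(S)=|S:R|^{1/2}.\]
If $L\leq S_0\leq S$, then $S_0\unlhd S$, and so $\eps(S_0)$ divides $\eps(S)$.

An \emph{$(M,L)$-pair} of $G$ is a pair $(T,\lambda)$, where $L\leq T\leq G$, $\lambda\in\Irr(T)$, and $\lambda_L$ is a multiple of a nonprincipal linear character $\alpha$. We say that the pair \emph{lies over} $\alpha$. Its \emph{degree} and its \emph{weight} are
\[d=|G:T|\lambda(1)\qquad\text{and}\qquad w=d\cdot\eps(T\cap M).\]
Note that $\eps(T\cap M)$ is the degree of the irreducible constituents of $\lambda_{T\cap M}$, so it divides $\lambda(1)$. The pair is \emph{linear} if $\lambda(1)=1$, in which case its weight is $|G:T|$. Pairs exist because $L'<L$. We denote the least weight of an $(M,L)$-pair by $\mu_G(M,L)$.

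\begin{lemma}\label{pullback}
Let $L\leq H\leq G$ and let $K$ be a homomorphic image of $H$. Write $\bar L$ and $\bar M$ for the images of $L$ and $H\cap M$, and assume that $\bar L\neq1$. Then $\mu_G(M,L)\leq|G:H|\,\mu_K(\bar M,\bar L)$.
\end{lemma}

\begin{proof}
Let $(\bar T,\lambda)$ be an $(\bar M,\bar L)$-pair of $K$, and let $T$ be the preimage of $\bar T$ in $H$. Then $T\cap M$ maps onto $\bar T\cap\bar M$. Inflating $\lambda$ to $T$ therefore multiplies the weight by $|G:H|$.
\end{proof}

The next lemma is our version of Taketa's argument.

\begin{lemma}\label{permutation}
Let $S\leq G$ with $L\not\leq S$, and put $c=|LS:S|$. Then
\[\mu_G(M,L)\leq|G:S|\,(1-1/c)<|G:S|.\]
\end{lemma}

\begin{proof}
We use induction on $|G:S|$. Let $S_1$ be a maximal subgroup of $LS$ containing $S$, and work modulo the core of $S_1$ in $LS$. The image of $L$ is a nontrivial solvable normal subgroup of a primitive permutation group. It thus contains an abelian minimal normal subgroup $W$, which is complemented by the image of $S_1$. In particular, $|W|=|LS:S_1|\leq c$. A nonprincipal linear character of $W$ extends to a linear character $\tau$ of its inertia group. If $T\leq LS$ is the preimage of this inertia group, then
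\[|G:T|\leq|G:LS|\,(|W|-1)=|G:S_1|\,(1-1/|W|)\leq|G:S|\,(1-1/c).\]
If $L\leq T$, then $(T,\tau)$ is a linear pair. Otherwise $\mu_G(M,L)<|G:T|$ by induction.
\end{proof}

We now carry out a Clifford reduction while keeping track of a given pair.

\begin{lemma}\label{reduction}
Let $(T_0,\lambda_0)$ be an $(M,L)$-pair over $\alpha$, of degree $d_0$ and weight $w_0$, and let $r$ be a prime. Then there are subgroups $Z\unlhd H\leq G$ with $L\leq Z\leq M$, an $H$-invariant linear character $\zeta$ of $Z$ extending $\alpha$, and a pair $(T,\lambda)$ with $Z\leq T\leq H$ and $\lambda\in\Irr(T|\zeta)$, such that the following hold.
\begin{enumerate}
\item[$(1)$] Every member of $\Irr(H|\zeta)$ induces irreducibly to $G$.
\item[$(2)$] The degree $d$ and weight $w$ of $(T,\lambda)$ satisfy $d\leq d_0$, $d_r\leq(d_0)_r$ and $w\leq w_0$.
\item[$(3)$] If $M\leq H$, then $Z$ is the only normal subgroup $A$ of $H$ with $Z\leq A\leq M$ on which the form $\langle\ ,\ \rangle$ is trivial.
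\end{enumerate}
\end{lemma}

\begin{proof}
Consider all choices of $H,Z,\zeta,T,\lambda$ that satisfy $(1)$ together with
\[d\leq d_0,\qquad d_r\leq(d_0)_r,\qquad \eps(T\cap M)\leq\eps(T_0\cap M).\]
All of them satisfy $(2)$. By the Clifford correspondence, one such choice is $I_G(\alpha),L,\alpha,T_0,\lambda_0$. Take a choice with $|H|$ minimal and, subject to this, with $|Z|$ maximal.

Suppose that $M\leq H$ and that $A$ is as in $(3)$. Let $\eta$ be an irreducible constituent of $\lambda^{AT}$ with $\eta(1)_r\leq\lambda^{AT}(1)_r$. As $\eta$ lies over $\zeta$ and $A/\ker\zeta$ is abelian, $\eta$ lies over a linear character $\zeta_1$ of $A$ extending $\zeta$. Put $H_1=I_H(\zeta_1)$ and $T_1=AT\cap H_1$, and let $\lambda_1\in\Irr(T_1|\zeta_1)$ be the Clifford correspondent of $\eta$. The members of $\Irr(H_1|\zeta_1)$ induce irreducibly to $H$, and hence to $G$. The pair $(T_1,\lambda_1)$ has degree $|G:AT|\eta(1)$. This is at most $d$, and its $r$-part is at most $d_r$.

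Put $S=T\cap M$. An element of $M$ fixes $\zeta_1$ exactly when it lies in $A^\perp$, and $A\leq A^\perp$. Hence
\[T_1\cap M=AS\cap A^\perp=A(S\cap A^\perp).\]
Since $A$ lies in the radical of this group, $\eps(T_1\cap M)=\eps(S\cap A^\perp)\leq\eps(S)$. Thus $H_1,A,\zeta_1,T_1,\lambda_1$ is one of the choices under consideration. It follows that $H_1=H$, and then that $A=Z$.
\end{proof}

\begin{lemma}\label{local}
In the situation of Lemma~\ref{reduction}, assume that $M'=L$ and $M\leq H$. Put $m=|G:H|$ and $n=w/m$. Then $H$ has a chief factor $V=E/Z$ with $E\leq M$, on which $\langle\ ,\ \rangle$ induces a nondegenerate $H$-invariant form. The group $M$ acts trivially on $V$. We have $|V|=e^2$, where $e$ is a power of a prime $p$ dividing the order of $\alpha$, and the following hold.
\begin{enumerate}
\item[$(1)$] If $\psi\in\Irr(H|\zeta)$, then $e$ divides $\psi(1)$, and $\psi_E$ is irreducible if $\psi(1)=e$. In particular, $me$ divides $d$.
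\item[$(2)$] The map $v\mapsto\nu_v=\langle v,\cdot\,\rangle$ is an $H$-equivariant embedding of $V$ in the group of linear characters of $M$. Each $\nu_v$ extends to a linear character $\tau_v$ of the stabilizer $H_v$.
\item[$(3)$] The integer $n$ is a multiple of $e$. Either $n\geq e^2$, or $V$ has a nonzero totally isotropic subspace whose $H$-orbit has length dividing $n/e$.
\item[$(4)$] There is a nonzero $v\in V$ with $|H:H_v|<n$ and $|H:H_v|_p<e$.
\end{enumerate}
\end{lemma}

\begin{proof}
The form is nontrivial on $M$ because $M'=L$, and $Z$ lies in its radical because $\zeta$ is $H$-invariant. So $Z<M$, and we may choose a chief factor $V=E/Z$ of $H$ with $E\leq M$. It is an elementary abelian $p$-group for some prime $p$, and $[E,M]\leq L\leq Z$. By Lemma~\ref{reduction}$(3)$, the radical of the form on $E$ is $Z$. Hence $V$ is a symplectic space over $\FF_p$, and $p$ divides the order of $\alpha$. As $\eps(E)=e$, we obtain $(1)$.

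The first assertion of $(2)$ follows from nondegeneracy. For $v=xZ$ and $h\in H_v$, we have $[x,h]\in Z$, and we define $\tau_v(h)=\zeta([x,h])$. Since $\zeta$ is $H$-invariant, $\tau_v$ is a homomorphism, and it agrees with $\nu_v$ on $M$.

Put $A=(T\cap E)/Z$, $B=A\cap A^\perp$ and $t=|H:TE|$. Then $|H:T|=t|V:A|$, and $TE$ stabilizes $B$. The integer $a=|A:B|^{1/2}=\eps(T\cap E)$ divides both $\eps(T\cap M)$ and $\lambda(1)$. Therefore
\[t\,|V:A|\,a^2\ \text{ divides }\ n.\]
Since $|B|\leq|A^\perp|=|V:A|$, we have $e^2=|V:A|\,|B|\,a^2\leq(|V:A|\,a)^2$. These numbers are powers of $p$, so $te$ divides $n$. If $B=0$, then $n\geq|V:A|\,a^2=e^2$. If $B\neq0$, then the length of its $H$-orbit divides $t$. This proves $(3)$.

If $n\geq e^2$, then any nonzero vector fixed by a Sylow $p$-subgroup of $H$ satisfies $(4)$. Otherwise $B\neq0$ and $t<e$. Choose a nonzero $v\in B$ fixed by a Sylow $p$-subgroup of $TE$. Then $|H:H_v|$ divides $t\,|TE:(TE)_v|$, where the second factor is prime to $p$ and less than $|B|\leq|V:A|$. So $(4)$ holds in this case too.
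\end{proof}

\section{Character pairs of symplectic groups}\label{sec3}

In this section, we construct pairs of small weight in irreducible subgroups of symplectic groups. These subgroups are not assumed to be solvable, so their natural modules need not lift to characteristic zero. We use two other sources of ordinary characters. The first is the Weil representation.

\begin{lemma}\label{Weil}
Let $U$ be a symplectic space of order $u^2$ over $\FF_p$. Let $C$ be a cyclic subgroup of $\Sp(U)$ acting homogeneously on $U$, and let $1\neq C_0\leq C$. Then the centralizer of $C$ in $\Sp(U)$ has a complex representation in which $C$ acts by scalars and $C_0$ acts nontrivially, with the following bound on its degree.
\begin{enumerate}
\item[$(1)$] If $|C|=2$, then the degree is at most $(u+1)/2$.
\item[$(2)$] If $|C|>2$, then the field $\FF_p[C]$ has square order $q_0^2$, and the degree is at most $(u+1)/(q_0+1)$.
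\end{enumerate}
\end{lemma}

\begin{proof}
We use the following two results of \cite{Gerardin}. For odd $p$, the group $\Sp(U)$ has a representation of degree $u$ in which the eigenspaces of $-1$ have dimensions $(u\pm1)/2$. For every prime power $q_0$, the function $x\mapsto(-1)^g(-q_0)^{\dim\ker(x-1)}$ is a character of $\GU_g(q_0)$.

The first result gives $(1)$. In case $(2)$, taking adjoints is an automorphism of order two of $\FF_p[C]$. So $U$ is a Hermitian space over this field, of dimension $g$ say. The centralizer of $C$ is $\GU_g(q_0)$, its center contains $C$, and $u=q_0^g$. In the character above, each nonprincipal linear character of the center has multiplicity $(u-(-1)^g)/(q_0+1)$. We take the eigenspace of one that is nontrivial on $C_0$.
\end{proof}

\begin{lemma}\label{lift}
Let $W$ be a module for a group $T$ over a finite field of characteristic $p$. Suppose that $S\unlhd T$ acts absolutely irreducibly on $W$ and induces a $p'$-group on it. Then the Brauer character of $W_S$, viewed as an ordinary character of $S$, extends to an ordinary character of $T$.
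\end{lemma}

\begin{proof}
We may assume that $W$ is faithful. The character $\theta\in\Irr(S)$ in question is $T$-invariant. Let $P/S$ be a Sylow subgroup of $T/S$. If $P/S$ is a $p$-group, then $\theta$ extends to $P$ by \cite[Corollary~8.16]{Isaacs}. Otherwise $P$ is a $p'$-group, and the Brauer character of $W_P$ is an extension. Now apply \cite[Corollary~11.31]{Isaacs}.
\end{proof}

We can now prove the main result of this section.

\begin{proposition}\label{symplectic}
Let $V$ be a symplectic space of order $e^2$ over $\FF_p$, and let $K\leq\Sp(V)$ be irreducible. Let $L\leq M$ be normal subgroups of $K$ with $L$ abelian, $L\neq1$ and $M'\leq L$. Put $\mu=\mu_K(M,L)$. If $\mu\geq e$, then one of the following holds.
\begin{enumerate}
\item[$(1)$] $e=2$, $\mu=2$ and $K\cong{\rm S}_3$.
\item[$(2)$] $e=3$, $\mu\leq4$ and $2\in\cd(K)$.
\item[$(3)$] $e=4$, $\mu=4$, and either $|L|=5$ and $|K|=20$, or $|L|=9$.
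\item[$(4)$] $e=8$, and $L$ is the center of an irreducible normal subgroup $P$ of $K$ which is extraspecial of order $27$ and exponent $3$.
\item[$(5)$] $e=9$, $\mu\leq16$, $|L|=2$, $4\in\cd(K)$, and $K$ has an irreducible normal $2$-subgroup.
\end{enumerate}
\end{proposition}

\begin{proof}
By Clifford's theorem, $L$ is a $p'$-group and $\Cent_V(L)=0$. If $e=2$, then $|L|=3$ and $\mu\leq|K:L|\leq2$, which gives $(1)$.

Suppose that $e=4$. As $\Sp_4(2)\cong{\rm S}_6$, we have $|L|\in\{3,5,9\}$. If $|L|=3$, then $V$ is a plane over $\FF_4$, and the determinant on $\Cent_K(L)$ gives a linear pair of weight at most $2$. If $|L|=5$, then $|K|$ divides $20$ and $\mu\leq|K:L|$. If $|L|=9$, then $V_L$ has two homogeneous components, each a line over $\FF_4$. The subgroup acting $\FF_4$-linearly on one of them has index at most $4$, and it gives a linear pair. So $(3)$ holds.

From now on, assume that $e\notin\{2,4\}$. Let $V_1$ be a homogeneous component of $V_L$, with stabilizer $K_1$. Let $S$ consist of the elements of $M\cap K_1$ that commute with $L$ in their action on $V_1$, so that $L\leq S\unlhd K_1$. Let $U$ be a homogeneous component of $(V_1)_S$, let $K_2$ be its stabilizer in $K_1$, and put $h=|K:K_2|$. Then $|V|=|U|^h$.

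The group $\bar S$ induced by $S$ on $U$ is nilpotent of class at most $2$, and it has a faithful simple module in characteristic $p$. It is therefore a $p'$-group with cyclic center. This center contains the image of $L$, which is nontrivial. Hence $F=\FF_p[\Zen(\bar S)]$ is a field of order $q=p^s\geq3$. As an $FS$-module, $U$ is the sum of $g$ copies of an absolutely irreducible module $W$ of dimension $\eps=|\bar S:\Zen(\bar S)|^{1/2}$. Every prime divisor of $\eps$ divides $|\Zen(\bar S)|$, and hence $q-1$. With $j=\eps h$, we have
\[e=q^{jg/2}.\]
Let $I$ be the subgroup of $K_2$ that acts $F$-linearly on $U$. Then $|K:I|\leq hs$ and $I\cap M=S$.

The group $I$ permutes the set $\Omega$ of simple $FS$-submodules of $U$, and $|\Omega|=(q^g-1)/(q-1)$. Applying Lemma~\ref{lift} to the stabilizer of a member of $\Omega$, we obtain
\begin{equation}\label{bound}
\mu\leq hs\,\eps^2\omega\qquad\text{whenever $I$ has an orbit of length $\omega$ on $\Omega$.}
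\end{equation}
If $\eps=1$ and $U$ is nondegenerate, then Lemma~\ref{Weil} applies with $C=\bar S$ and with $C_0$ the image of $L$. An irreducible constituent of the resulting character of $I$ gives a pair whose weight equals its degree. We consider the following cases.

\medskip
{\bf Case 1.} $j=1$.

Here $U=V$ and $\eps=1$. If $|\bar S|=2$, then $\mu\leq(e+1)/2<e$. Otherwise $q=q_0^2$, $e=q_0^g$ and $\mu\leq s(e+1)/(q_0+1)$. We have $s=2\log_pq_0\leq q_0$, with equality only if $q_0\in\{2,4\}$. It follows that $\mu<e$, both when $g\geq2$ and when $g=1$, since $e\notin\{2,4\}$. So this case cannot occur.

\medskip
{\bf Case 2.} $j=2$.

Now $e=q^g$. Assume first that $(\eps,h)=(1,2)$. By \eqref{bound}, $\mu\leq2s(e-1)/(q-1)$, which is less than $e$ unless $q=4$. Let $q=4$, so that $g\geq2$. Then $U$ is one of the two homogeneous components of $V_L$ or of $V_S$, and its simple summands are self-dual because $|\bar S|=3$. So $U$ is nondegenerate. Lemma~\ref{Weil} now gives $\mu\leq4(2^g+1)/3<4^g$, a contradiction.

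Assume next that $(\eps,h)=(2,1)$. Then $q$ is odd and $\mu\leq4s(e-1)/(q-1)$, which forces $q=3$. Hence $L=\{\pm1\}$, $I=K$, and $M=S$ is dihedral or quaternion of order $8$. If $g=1$, then $e=3$, and $(2)$ holds by \eqref{bound} and Lemma~\ref{lift}. Let $g\geq2$.

If $M$ is dihedral, let $C$ be its cyclic subgroup of order $4$. Then $|K:\Cent_K(C)|\leq2$ and $\Cent_M(C)=C$. Lemma~\ref{Weil} yields $\mu\leq2(e+1)/4<e$, a contradiction.

If $M$ is quaternion, then $W$ is symplectic and $V=W\otimes Y$, where $Y$ is a nondegenerate orthogonal space of dimension $g$ over $\FF_3$. The members of $\Omega$ are the subspaces $W\otimes y$, and $W\otimes y$ is totally isotropic exactly when $y$ is singular. The group $K$ is transitive on $\Omega$, since otherwise we could take $\omega\leq(e-1)/4$ in \eqref{bound}. So $Y$ is anisotropic, $g=2$ and $e=9$. The centralizer of $M$ in $\Sp(V)$ is ${\rm O}(Y)$, which is dihedral of order $8$. Thus $K$ normalizes the cyclic subgroup $C$ of order $4$ in ${\rm O}(Y)$. Now $V$ is a plane over $\FF_3[C]=\FF_9$, on which $M$ is absolutely irreducible. Lemma~\ref{lift}, applied to $\Cent_K(C)$, gives $\mu\leq2\cdot2^2<9$, again a contradiction.

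\medskip
{\bf Case 3.} $j\geq3$.

By \eqref{bound}, the inequality
\begin{equation}\label{ineq}
hs\,\eps^2\,\frac{q^g-1}{q-1}<q^{jg/2}
\end{equation}
must fail. Replacing $g$ by $g+1$ multiplies the left side by at most $q+1$, and the right side by at least $q^{3/2}>q+1$. So once \eqref{ineq} holds for some value of $g$, it holds for all larger values.

For $g=1$, the inequality reads $s\eps j<q^{j/2}$. The stronger inequality $sj^2<q^{j/2}$ holds when $q\geq5$ and $(q,j)\neq(8,3)$, when $q=4$ and $j\geq7$, and when $q=3$ and $j\geq8$. Recall that $\eps$ divides $j$ and that its prime divisors divide $q-1$. This leaves $(q,j,\eps)=(8,3,1)$; $q=4$ with $j\leq6$ and $\eps\in\{1,3\}$; and $q=3$ with $j\leq7$ and $\eps\in\{1,2,4\}$. Substitution shows that the only failures are $(q,\eps,h)=(3,4,1)$ and $(4,3,1)$.

Let $(q,\eps,h)=(3,4,1)$. For $g=2$, \eqref{ineq} reads $64<81$, so $g=1$. Then $e=9$, $L=\{\pm1\}$ and $I=K$, and $S$ is an irreducible normal subgroup of order $32$. So $(5)$ holds by \eqref{bound} and Lemma~\ref{lift}.

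Finally, let $(q,\eps,h)=(4,3,1)$. For $g=3$, \eqref{ineq} reads $378<512$, so $g\leq2$. If $g=2$, then $V=W\otimes Y$ for a Hermitian plane $Y$ over $\FF_4$. Exactly two of the five members of $\Omega$ are then nondegenerate, and \eqref{bound} gives $\mu\leq36<64$. So $g=1$ and $e=8$. Now $S$ is an irreducible extraspecial normal subgroup of order $27$ with center $L$. If $S$ had exponent $9$, then $I$ would permute the three eigenlines of the characteristic subgroup $\{x\in S\mid x^3=1\}$ in $\FF_4^3$. The stabilizer of one of them would give a linear pair of weight at most $6$. Hence $(4)$ holds.
\end{proof}

\section{Derived lengths of normal subgroups}\label{sec4}

In this section, $N\neq1$ is a solvable normal subgroup of an arbitrary group $G$. Write $N_k=N^{(k)}$ for the terms of its derived series, with $N_0=N$, and put $N_{-1}=N$. For $0\leq k<\dl(N)$, we call an $(N_{k-1},N_k)$-pair a \emph{$k$-pair}, and we put
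\[\mu_k=\mu_G(N_{k-1},N_k),\qquad\mu_{-1}=0.\]
If $(T,\lambda)$ is a $k$-pair, then the degrees of all irreducible constituents of $\lambda^G$ lie in $\cd(G|N)$.

\begin{lemma}\label{monotone}
For $0\leq k<\dl(N)$, we have $\mu_{k-1}<\mu_k$.
\end{lemma}

\begin{proof}
We may assume that $k\geq1$. Apply Lemma~\ref{reduction} to a $k$-pair of weight $\mu_k$. If $N_{k-1}\not\leq H$, then $\mu_{k-1}<|G:H|\leq\mu_k$ by Lemma~\ref{permutation}. Otherwise take $v$ as in Lemma~\ref{local}$(4)$. Then $(H_v,\tau_v)$ is a linear $(k-1)$-pair of weight less than $\mu_k$.
\end{proof}

Both of our theorems will follow from the next result.

\begin{theorem}\label{main}
For $0\leq l<\dl(N)$, at least $l+1$ members of $\cd(G|N)$ are less than or equal to $\mu_l$.
\end{theorem}

\begin{proof}
Suppose that $l$ is the least index for which this is false. Let $D$ be the set of members of $\cd(G|N)$ not exceeding $\mu_l$, so that $|D|\leq l$. By Lemma~\ref{monotone} and the choice of $l$,
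\begin{equation}\label{count}
\text{at most $l-i-1$ members of $D$ exceed $\mu_i$, for $-1\leq i<l$.}
\end{equation}

For $0\leq k\leq l$, a \emph{configuration of level $k$} consists of a $k$-pair $(T,\lambda)$, a prime $r$ and a set $X\subseteq D$ of size $l-k$, subject to the following conditions.
\begin{enumerate}
\item[(a)] The weight of the pair is at most $\mu_l$.
\item[(b)] Every $x\in X$ satisfies $x>2\mu_{k-1}$ and $x_r>d_r$, where $d$ is the degree of the pair.
\item[(c)] If $X\neq\emptyset$, then the pair lies over a linear character of order $r$.
\end{enumerate}
An $l$-pair of weight $\mu_l$, together with any prime and the empty set, is a configuration of level $l$. Choose a configuration whose level $k$ is as small as possible. By \eqref{count}, $X$ is exactly the set of members of $D$ exceeding $\mu_{k-1}$.

\medskip
{\bf Claim 1.} We have $k\geq1$, and we may assume that $(T,\lambda)$ is as in Lemma~\ref{local}, with $M=N_{k-1}$ and $L=N_k$.

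Replace the pair by the one given by Lemma~\ref{reduction} for the prime $r$. This preserves (a), (b) and (c). Let $\chi$ be an irreducible constituent of $\lambda^G$ with $\chi(1)_r\leq d_r$. Then $\chi(1)\in D\setminus X$, so $\chi(1)\leq\mu_{k-1}$. In particular, $k\geq1$. By Lemma~\ref{reduction}$(1)$, $\chi=\psi^G$ for some $\psi\in\Irr(H|\zeta)$, and so $|G:H|\leq\mu_{k-1}$. Lemma~\ref{permutation} now gives $N_{k-1}\leq H$, which proves the claim.

\medskip
We keep the characters $\chi$ and $\psi$, and use the notation $m,n,V,e,p,\nu_v,\tau_v$ of Lemma~\ref{local}. Note that $mn\leq\mu_l$. If $X\neq\emptyset$, then $p=r$ by (c). As $me$ divides both $d$ and $\chi(1)$, we have
\begin{equation}\label{parts}
\chi(1)_p\geq m_pe,\qquad\text{and}\qquad x_p>m_pe\ \text{ for all }x\in X.
\end{equation}
Fix a vector $v_0$ as in Lemma~\ref{local}$(4)$. Then $(H_{v_0},\tau_{v_0})$ is a linear $(k-1)$-pair over a character of order $p$. Its degree is less than $mn$, and the $p$-part of its degree is less than $m_pe$.

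\medskip
{\bf Claim 2.} We have $k\geq2$ and $N_{k-2}\leq H$.

Otherwise $\mu_{k-2}<m$, either because $k=1$ or by Lemma~\ref{permutation}. Then $\chi(1)\geq me>2\mu_{k-2}$. The members of $X$ also exceed $2\mu_{k-2}$, by Lemma~\ref{monotone}. In view of \eqref{parts}, the pair $(H_{v_0},\tau_{v_0})$, the prime $p$ and the set $X\cup\{\chi(1)\}$ form a configuration of level $k-1$. This contradicts the choice of $k$.

\medskip
{\bf Claim 3.} Let $0\neq v\in V$, and let $c$ be the length of its $N_{k-2}$-orbit. Then $c>1$, and every irreducible constituent of $\tau_v^G$ has degree at least $\mu_{k-2}\,c/(c-1)$.

If $c=1$, then $N_{k-2}\leq H_v$, so the linear character $\tau_v$ is trivial on $N_{k-2}'=N_{k-1}$. This is impossible, as $\nu_v$ is nonprincipal. Every irreducible constituent of $\tau_v^G$ lies over $\nu_v$, so its degree is at least $|G:I_G(\nu_v)|$. The $N_{k-2}$-orbit of $\nu_v$ has length $c$, and the claim follows from Lemma~\ref{permutation}.

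\medskip
Let $y$ be the degree of an irreducible constituent of $\tau_{v_0}^G$, chosen so that $y_p<m_pe$. Then $y<mn$ and $y\in D\setminus X$, so Claim~3 gives
\[\mu_{k-2}<y\leq\mu_{k-1}.\]
By \eqref{count}, $y$ is the only member of $D\setminus X$ exceeding $\mu_{k-2}$. The members of $X$ exceed $2y$ by (b). Together with \eqref{parts}, this shows that
\begin{equation}\label{unique}
\text{if $z\in D$ and $z>\mu_{k-2}$, and if $z_p\leq m_pe$ or $z\leq2y$, then $z=y$.}
\end{equation}

Put $K=H/\Cent_H(V)$, and let $\bar L$ and $\bar M$ be the images in $K$ of $N_{k-2}$ and $H\cap N_{k-3}$. Then $\bar L$ is abelian, since $N_{k-1}$ acts trivially on $V$, and $\bar L\neq1$ by Claim~3. Write $\mu=\mu_K(\bar M,\bar L)$. By \eqref{parts}, $\chi(1)\neq y$. As $\chi(1)\in D\setminus X$, it follows that $\chi(1)\leq\mu_{k-2}$. Using Lemma~\ref{pullback}, we obtain
\begin{equation}\label{squeeze}
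me\leq m\psi(1)\leq\mu_{k-2}\leq m\mu.
\end{equation}
So $K$ is one of the exceptions in Proposition~\ref{symplectic}. The remaining claims rule them out.

\medskip
{\bf Claim 4.} $e\notin\{2,3,9\}$.

In these cases $\mu<2e$, so $\psi(1)=e$ by \eqref{squeeze}, and $\psi_E$ is irreducible. There is $\beta\in\Irr(K)$ of degree $b$, where $b=2$ if $e\leq3$ and $b=4$ if $e=9$. In each case $eb>\mu$. By Gallagher's theorem \cite[Corollary~6.17]{Isaacs}, $\psi\beta\in\Irr(H|\zeta)$. Hence $z=meb$ lies in $\cd(G|N)$, and $z>\mu_{k-2}$.

We check that $eb\leq n$. The integer $n$ is a multiple of $e$, and $n>y/m>e$. This suffices when $e\leq3$. If $e=9$, then $|\bar L|=2$, so $y\geq2\mu_{k-2}\geq18m$ by Claim~3, and $n>18$. Since $K$ has an irreducible normal $2$-subgroup, every $K$-orbit of nonzero proper subspaces has even length. By Lemma~\ref{local}$(3)$, either $n\geq81$ or $n/9$ is even. So $n\geq36$.

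Thus $z\in D$. If $p=3$, then $z_p=m_pe$, and if $e=2$, then $z=4m<2y$. So $z=y$ by \eqref{unique}. But $y_p<m_pe\leq z_p$, a contradiction.

\medskip
{\bf Claim 5.} $e\neq4$.

Suppose that $e=4$, so that $\mu_{k-2}=4m$ by \eqref{squeeze}. Under the isomorphism $\Sp_4(2)\cong{\rm S}_6$, the nonzero vectors correspond to the $2$-subsets of six points. The orbits of $K$ on them have lengths $5$ and $10$ if $|\bar L|=5$, and lengths $6$ and $9$ if $|\bar L|=9$. In the first case $\bar L$ is irreducible. In the second, its only nonzero proper invariant subspaces are two nondegenerate planes. So the odd order group $\bar L$ stabilizes no nonzero totally isotropic subspace, and $n\geq12$ by Lemma~\ref{local}$(3)$.

Let $\tilde H\geq H$ be the stabilizer in $G$ of the group $\{\nu_v\mid v\in V\}\cong V$ of linear characters of $N_{k-1}$. Then $\tilde H$ induces a subgroup of $\GL_4(2)$ normalizing $\bar L$. The full normalizer of $\bar L$ in $\GL_4(2)$ is $\Gamma{\rm L}_1(16)$ or ${\rm S}_3\wr{\rm C}_2$. It has a subgroup ${\rm C}_{15}$ or ${\rm C}_3\times{\rm S}_3$ of index $4$, which contains $\bar L$ and has a linear character nontrivial on $\bar L$. Therefore $4m=\mu_{k-2}\leq4|G:\tilde H|$, and so $\tilde H=H$.

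If $v$ generates $V$ as an $\bar L$-module, then $I_G(\nu_v)\leq\tilde H$, because $N_{k-2}\unlhd G$. Hence $I_G(\nu_v)=H_v$, and $\tau_v^G$ is irreducible. If $|\bar L|=5$, this applies to every nonzero $v$. Then $5m$ and $10m$ both lie in $D$, and both equal $y$ by \eqref{unique}, which is absurd. If $|\bar L|=9$, it applies to the orbit of length $9$, and so $y=9m$. For $v$ in the orbit of length $6$, an irreducible constituent of $\tau_v^G$ has degree greater than $4m$ and at most $6m$. This contradicts \eqref{unique}.

\medskip
{\bf Claim 6.} $e\neq8$.

Suppose that $e=8$, and let $P$ be as in Proposition~\ref{symplectic}$(4)$. Then $V$ is a space of dimension $3$ over $\FF_4$, on which $\bar L=\Zen(P)$ acts by scalars. By Claim~3 and \eqref{squeeze}, for $v\neq0$ every irreducible constituent of $\tau_v^G$ has degree at least $\frac32\mu_{k-2}\geq12m$. In particular, $y\geq12m$.

On restriction to a maximal subgroup of $P$, the space $V$ is the sum of three nonisomorphic self-dual simple modules over $\FF_2$. All invariant subspaces of such a subgroup are therefore nondegenerate. So the $P$-orbit of a nonzero totally isotropic subspace has length at least $9$, and $n\geq64$ by Lemma~\ref{local}$(3)$.

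Each of the twelve noncentral subgroups of order $3$ in $P$ fixes exactly three nonzero vectors, and no larger subgroup fixes any. Hence $P$ has four orbits of length $9$ and one of length $27$ on the nonzero vectors. It follows that $K$ has an orbit of length $27$, and an orbit of length $9i$ for some $i\in\{1,2,4\}$. Let $v$ lie in either of these two orbits. Then $\tau_v^G$ has degree at most $36m$, so the degrees of its irreducible constituents lie in $D$. One of them has $2$-part at most $4m_2$, and so equals $y$ by \eqref{unique}. Any other is at most $36m-y\leq2y$, and so equals $y$ as well. Thus $y$ divides both $27m$ and $9im$. Then $y$ divides $9m$, contrary to $y\geq12m$.

\medskip
Claims 4, 5 and 6 exclude every case of Proposition~\ref{symplectic}, and the theorem follows.
\end{proof}

\begin{proof}[\bf Proof of Theorems~A and~B]
Both statements are clear if $N=1$. Otherwise Theorem~A is obtained by taking $l=\dl(N)-1$ in Theorem~\ref{main}.

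For Theorem~B, we may assume that $N/(N\cap\ker\chi)$ has derived length $l+1\geq1$. Then $\chi$ lies over a nonprincipal linear character $\alpha$ of $N_l$. Let $T=I_G(\alpha)$, and let $\lambda\in\Irr(T|\alpha)$ be the Clifford correspondent of $\chi$. Then $(T,\lambda)$ is an $l$-pair of degree $\chi(1)$ and of weight at most $\chi(1)\lambda(1)$. Hence $\mu_l\leq\chi(1)^2$, and Theorem~\ref{main} applies.
\end{proof}

\section{Examples}

Equality holds in Theorem~A when $N=G$ is ${\rm C}_2$, ${\rm S}_3$, ${\rm S}_4$ or $\GL_2(3)$. It also holds for the Frobenius group $\FF_7^2\rtimes Q$, where $Q\leq\SL_2(7)$ is the binary octahedral group. This group has derived length $5$ and degrees $1,2,3,4,48$. We do not know whether equality occurs for arbitrarily large derived lengths.

Theorem~A cannot be proved by discarding one degree at each step of the derived series. Indeed, if $G=\GL_2(3)$ and $N=\SL_2(3)$, then $\cd(G|N)=\cd(G|N')=\{2,3,4\}$.

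Next, let $p>11$ be a prime, let $E$ be extraspecial of order $p^3$ and exponent $p$, and let $G=E\rtimes\SL_2(p)$. The faithful irreducible characters of $E$ extend to $G$. The nonprincipal linear characters of $E$ form a single orbit, with stabilizers of order $p$ in $\SL_2(p)$. Hence
\[\cd(G|E)=\{p^2-1\}\cup\{pa\mid a\in\cd(\SL_2(p))\}.\]
The two least members of this set are $p$ and $p(p-1)/2$. Since $G$ has a faithful irreducible character of degree $p$, the exponent $2$ in Theorem~B cannot be replaced by any smaller constant.

The same group shows why nonlinear pairs are needed when $G$ is nonsolvable. Take $K=\SL_2(p)$ and $L=M=\Zen(K)$ in Proposition~\ref{symplectic}, so that $e=p$. The group $K$ is perfect, and its proper subgroups have index at least $p+1$ by \cite[Satz~II.8.28]{Huppert}. So every linear pair has weight greater than $e$, whereas the Weil representation gives a pair of weight at most $(p+1)/2$.

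Theorem~A suggests the following statement, in which neither $G$ nor $N$ is assumed to be solvable.

\begin{conjecture}
Let $N$ be a normal subgroup of a finite group $G$. Then $N$ has a series of normal subgroups of $G$, of length at most $|\cd(G|N)|$, in which every factor is abelian or a direct product of nonabelian simple groups.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{Berger} T. R. Berger, Characters and derived length in groups of odd order, J. Algebra {\bf 39} (1976), 199--207.

\bibitem{Gerardin} P. G\'erardin, Weil representations associated to finite fields, J. Algebra {\bf 46} (1977), 54--101.

\bibitem{Gluck} D. Gluck, Bounding the number of character degrees of a solvable group, J. London Math. Soc. (2) {\bf 31} (1985), 457--462.

\bibitem{Huppert} B. Huppert, Endliche Gruppen I, Springer, Berlin, 1967.

\bibitem{Isaacs75} I. M. Isaacs, Character degrees and derived length of a solvable group, Canad. J. Math. {\bf 27} (1975), 146--151.

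\bibitem{Isaacs} I. M. Isaacs, Character theory of finite groups, Academic Press, New York, 1976.

\bibitem{IK} I. M. Isaacs and G. Knutson, Irreducible character degrees and normal subgroups, J. Algebra {\bf 199} (1998), 302--326.

\bibitem{Keller} T. M. Keller, Orbit sizes and character degrees III, J. Reine Angew. Math. {\bf 545} (2002), 1--17.

\bibitem{Kildetoft} T. Kildetoft, Bounding the derived length of a solvable group: an improvement on a result by Gluck, Comm. Algebra {\bf 40} (2012), 1856--1859.

\bibitem{Lewis08} M. L. Lewis, An overview of graphs associated with character degrees and conjugacy class sizes in finite groups, Rocky Mountain J. Math. {\bf 38} (2008), 175--211.

\bibitem{Moreto} A. Moret\'o, Methods and questions in character degrees of finite groups, arXiv:2209.09221.

\bibitem{MT} A. Moret\'o and P. H. Tiep, Prime divisors of character degrees, J. Group Theory {\bf 11} (2008), 341--356.

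\bibitem{Palfy} P. P. P\'alfy, On the character degree graph of solvable groups, I. Three primes, Period. Math. Hungar. {\bf 36} (1998), 61--65.

\bibitem{Taketa} K. Taketa, \"Uber die Gruppen, deren Darstellungen sich s\"amtlich auf monomiale Gestalt transformieren lassen, Proc. Imp. Acad. Tokyo {\bf 6} (1930), 31--33.

\bibitem{TV} H. P. Tong-Viet, Finite groups whose prime graphs are regular, arXiv:1307.2175.

\bibitem{Pre17} All finite solvable groups satisfy the Taketa inequality, preprint (2017), arXiv:1704.06858.

\bibitem{Pre26} Canonical and Brauer character degrees relative to normal subgroups, preprint (2026), arXiv:2612.06490.

\end{thebibliography}

\end{document}
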